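\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Birational boundedness in positive characteristic]{On birational boundedness of Fano varieties in positive characteristic}
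\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming resolution of singularities, we prove that varieties of $\epsilon$-Fano type are birationally bounded in every dimension and every characteristic $p>0$. Under the same assumption, we bound their anti-canonical volumes from above and their $\alpha$-invariants from below. The proof uses neither the Minimal Model Program nor vanishing theorems, and no Frobenius splitting condition is imposed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix a prime $p$, and all fields have characteristic $p$. A normal projective variety $X$ over an algebraically closed field is \emph{of $\epsilon$-Fano type} if some effective $\bQ$-divisor $B$ makes $(X,B)$ an $\epsilon$-lc pair with $-(K_X+B)$ nef and big. We then call $(X,B)$ an \emph{$\epsilon$-lc weak log Fano pair}.

The central problem about these varieties is the Borisov--Alexeev--Borisov conjecture. We state it together with the two weaker forms studied over $\mathbb C$ by C.~Jiang \cite{Jiang}.

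\begin{conj}
Let $n>0$ be an integer and $\epsilon>0$. The $n$-dimensional varieties of $\epsilon$-Fano type
\begin{enumerate}
\item {\rm (BAB$_n$)} form a bounded family;
\item {\rm (BBAB$_n$)} form a birationally bounded family;
\item {\rm (WBAB$_n$)} have bounded anti-canonical volumes.
\end{enumerate}
\end{conj}

In characteristic zero, Jiang proved BBAB$_3$ and WBAB$_3$, and Birkar \cite{Bir1,Bir2} proved the whole conjecture. Their arguments rest on the Minimal Model Program and on Kawamata--Viehweg vanishing. In characteristic $p$ the first is not available in higher dimensions and the second is false.

We give a different argument, which works for every $n$ and every $p$. Its only unproved input is resolution of singularities, in the following form.

\medskip
\noindent{\bf (Res)} \emph{Let $Y$ be an integral projective scheme over a field $\kappa$ with $[\kappa:\kappa^p]<\infty$, and let $Z\subsetneq Y$ be closed. There is a proper birational morphism $\pi:Y'\to Y$ with $Y'$ regular, such that $\pi^{-1}(Z)$ and the exceptional locus lie in a simple normal crossing divisor.}
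\medskip

\begin{thm}\label{thm main}
Assume {\rm (Res)}. Given $n$ and $\epsilon>0$, there are a positive integer $m$ and positive numbers $M$ and $\alpha$, depending only on $n$, $\epsilon$, and $p$, such that every $n$-dimensional $\epsilon$-lc weak log Fano pair $(X,B)$ satisfies the following:
\begin{itemize}
\item[(i)] $|-mK_X|$ defines a birational map;
\item[(ii)] $\Vol(X,-K_X)\leq M$;
\item[(iii)] $(X,B+tG)$ is lc whenever $0\leq t\leq\alpha$, $G\sim_\bQ-(K_X+B)$, and $G+B\geq0$.
\end{itemize}
\end{thm}

The coefficients of $B$ are arbitrary, and $K_X$ need not be $\bQ$-Cartier. Part (iii) contains the characteristic $p$ forms of Ambro's conjecture on $\alpha$-invariants and of its generalization GA$_n$ in \cite{Jiang}.

\begin{cor}\label{cor main}
Assume {\rm (Res)}. Then {\rm BBAB}$_n$ and {\rm WBAB}$_n$ hold in characteristic $p$ for all $n$. The anti-canonical volumes are also bounded away from zero.
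\end{cor}

We do not prove BAB$_n$ itself. Our constants are not effective, and we do not show that they are independent of $p$.

\subsection{Conjectures and historical remarks}
Alexeev \cite{Ale} proved BAB$_2$ in all characteristics, and the toric case is due to A.~Borisov and L.~Borisov \cite{BB}. For surfaces over imperfect fields, see \cite{BD}. Recently J.~Liu and X.~Jiang proved BAB$_3$ when $p$ exceeds an absolute constant; see \cite{XJ} and the account of Liu's work given there. In arbitrary dimension, Luo \cite{Luo} bounded the globally $F$-regular Fano varieties whose global $F$-signature is bounded from below.

Resolution is known in dimension at most three \cite{CP}. An anonymous formal proof of resolution in positive and mixed characteristic was made public in December 2026 \cite{BK}. We have checked neither that proof nor that its statement covers (Res), so we keep (Res) as a hypothesis. We apply it only to auxiliary varieties, which are defined over possibly imperfect fields.

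Several of our tools have antecedents. Our description of log discrepancies is in the spirit of Temkin's K\"ahler seminorm \cite{Tem} and of Canton's work \cite{Can}, and retractions are used as in \cite{JM}. Theorem \ref{thm gap} is a Frobenius version of the principle that a gap in the orders of vanishing at a general point produces a fibration (cf.\ \cite{HK,AI}). Lemma \ref{lem zorn} adapts Berkovich's proof that the spectrum of a Banach ring is nonempty \cite{Ber}. Theorem \ref{thm approx} is a substitute for Xu's theorem on the Jonsson--Musta\c t\u a conjecture \cite{Xu}, whose proof needs bounded complements. Its last step is a Diophantine approximation, as in the toric case. Its proof measures the failure of a valuation to be Abhyankar by a Frobenius defect (cf.\ \cite{DS}).

\subsection{Sketch of the proof}
We study the anti-canonical ring together with its Cartier operator. Given a sequence of counterexamples, we pass to an ultraproduct. Section \ref{sec fib} produces a fibration whose generic fiber is bounded and along whose base the linear system is arbitrarily positive. It replaces the Mori fibration of \cite{Jiang}. Positivity along the base lets us turn filtrations preserved by the Cartier operator into horizontal valuations of non-positive log discrepancy. This is enough for (i).

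For (ii) and (iii), the horizontal valuation $v$ may be very far from divisorial, while the $\epsilon$-lc condition concerns only $\bZ$-valued divisorial valuations. We therefore approximate multiples of $v$ by such valuations. Let $\delta_N$ be the error with which logarithmic forms of degree $N$ compute the log discrepancy of $v$. The key point is that $\delta_N$ is smaller than any given power of $1/N$ infinitely often. Otherwise the Cartier operator would strictly increase a certain filtration on a log canonical variety, which an algebraic identity between logarithmic forms forbids.

\section{Preliminaries}

From now on we assume (Res).

\subsection{Notation and conventions}
We write $q=p^e$. Valuations are real-valued unless stated otherwise, and $0$ denotes the trivial valuation. A valuation of $F/\kappa$ is one that is trivial on $\kappa$. Divisorial valuations are $\bZ$-valued. The log discrepancy $A_{X,B}$ of a pair is extended by homogeneity to their real multiples, with $A_{X,B}(0)=0$. Thus $\epsilon$-lc means that $A_{X,B}\geq\epsilon$ on all divisorial valuations.

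A \emph{norm} on a finite-dimensional $\kappa$-vector space is a $\kappa^\times$-invariant real function $\lambda$ on the nonzero vectors with $\lambda(f+g)\geq\min\{\lambda(f),\lambda(g)\}$. It has an \emph{adapted} basis, for which $\lambda(\sum c_jf_j)=\min_{c_j\neq0}\lambda(f_j)$. Suprema of values are always taken over nonzero elements. For a subset $V$ of a field containing $\kappa$, its span is denoted by $\kappa V$, and the set of products of $k$ of its elements by $V^{\langle k\rangle}$.

We fix a non-principal ultrafilter on the positive integers. Limits in $i$ and the words ``almost all $i$'' refer to it. We use \L o\'s's theorem freely.

\subsection{The Cartier operator and log discrepancies}\label{sec cartier}
A field $K$ is $F$-finite of \emph{$p$-rank} $r$ if $[K:K^p]=p^r$. In a finitely generated extension the $p$-rank increases by the transcendence degree. Given a $p$-basis $x=(x_1,\dots,x_r)$, each $f\in K$ has unique \emph{components} $f_\alpha$ of order $q$, defined by
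$$f=\sum_{\alpha\in[0,q)^r}f_\alpha^qx^\alpha.$$
A \emph{form} is a nonzero element of $\bigwedge^r\Omega_{K/\bF_p}$. Put $dx=\bigwedge dx_j$ and $\dlog x=dx/\prod x_j$. The Cartier operator, given by $\mathcal C^e(f\dlog x)=f_0\dlog x$, does not depend on $x$.

Fix a form $\omega$. Define $T:K\to K$ by $\mathcal C(f\omega)=T(f)\omega$, and put $J_x=\omega/\dlog x$ and $h=dx/\omega$. Then
\begin{equation}\label{eq T}
T^e(g^qf)=gT^e(f),\qquad T(1/J_x)=1/J_x,\qquad hf_\alpha=T^e\Big(hf\prod_j x_j^{q-1-\alpha_j}\Big).
\end{equation}
For a valuation $v$ we set
$$A(v)=\sup_xv(J_x),\qquad\delta_x(v)=A(v)-v(J_x)\geq0.$$

Let $K$ be finitely generated over $\kappa$. We claim that every valuation $v$ of $K/\kappa$ with $A(v)<\infty$ satisfies
\begin{equation}\label{eq C}
v(T^ef)+A(v)\geq\frac1q\big(v(f)+A(v)\big).
\end{equation}
Call $x$ \emph{orthogonal} for $v$ if always $v(f)=\min v(f_\alpha^px^\alpha)$. In that case \eqref{eq C} clearly holds with $v(J_x)$ in place of $A(v)$. Applying it to $f=1/J_{x'}$ gives $v(J_{x'})\leq v(J_x)$, so that $A(v)=v(J_x)$.

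In general, take a \emph{log smooth model}. By this we mean a regular proper model $Y$ of $K/\kappa$ with a simple normal crossing divisor $D$, outside which $\omega$ has no zero or pole. Near any point of $Y$ there is a $p$-basis $x$ consisting of units and of equations $y_j$ of the components of $D$ through that point. There $J_x$ is a unit times a Laurent monomial in the $y_j$. Apply this at the center of $v$, and let $\rho(v)$ be the monomial valuation with weights $v(y_j)$. It is the \emph{retraction} of $v$, and $x$ is orthogonal for it. Hence
\begin{equation}\label{eq retract}
\rho(v)\leq v\ \text{ on }\mathcal O(Y\setminus D),\qquad A(\rho(v))=v(J_x)\leq A(v).
\end{equation}
In particular, $\rho(v)=v$ on units of $Y\setminus D$, and by (Res) any finite subset of $K^\times$ can be made to consist of such units. This proves \eqref{eq C}.

The monomial valuations of $(Y,D)$ form a finite union of rational cones, called the \emph{skeleton}. On each cone $A$ is linear with integer coefficients, and $w\mapsto w(f)$ is concave for $f\in\mathcal O(Y\setminus D)$.

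\subsection{Frobenius systems}

\begin{definition}
A \emph{system} on a field $K$ of $p$-rank $r\geq1$ consists of a form $\omega$, a number $c\geq1$, and an increasing family of additive subgroups $V_m\subset K$ for real $m\geq0$, such that
\begin{enumerate}
\item $1\in V_0$ and $V_mV_{m'}\subset V_{m+m'}$;
\item $T^e(V_m)\subset V_{m/q+c}$;
\item some $V_m$ generates the field $K$, and each such $V_m$ contains a $p$-basis $x$ with $dx/\omega\in V_{rm+c}$.
\end{enumerate}
Its \emph{level} is the least positive integer $m$ such that $V_m$ generates $K$. For two valuations we put
$$\Delta(v,w)=\sup\Big\{\frac{v(f)-w(f)}m\ \Big|\ m>0,\ f\in V_m\Big\}.$$
\end{definition}

The next lemma controls all degrees by a single one.

\begin{lem}\label{lem fujita}
Let $N\geq c$, and let $x\subset V_N$ be a $p$-basis with $h=dx/\omega\in V_{rN+c}$.
\begin{enumerate}
\item The group $V=h^{-1}V_{(2r+2)N}$ contains $V_N$ and all components of its own elements. It also contains the components of order $q$ of the elements of $V_{qN}$.
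\item If $v$ satisfies \eqref{eq C}, then for every valuation $w$ and every $k>0$,
$$k\Delta(v,w)\leq\delta_x(v)+\sup_{V_{k+(r+2)N}}(v-w)+|(v-w)(h)|+\sum_j|(v-w)(x_j)|.$$
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq T}, $hf\in V_m$ implies $hf_\alpha\in V_{m/q+(r+1)N}$, and $f\in V_m$ implies $hf_\alpha\in V_{m/q+(r+2)N}$. This gives (1).

For (2), let $f\in V_m$ and $g=f^{\lfloor qk/m\rfloor}$. For some $\alpha$ we have $w(g)\geq w(g_\alpha^qx^\alpha)$. Applying \eqref{eq C} to the form $\dlog x$ and the function $gx^{-\alpha}$ gives $v(g)\leq v(g_\alpha^qx^\alpha)+q\delta_x(v)$. Moreover $hg_\alpha\in V_{k+(r+2)N}$. Subtract the two inequalities, divide by $q$, and let $q\to\infty$.
\end{proof}

\subsection{The anti-canonical system}\label{sec anti}
Let $(X,B)$ be an $\epsilon$-lc weak log Fano pair of dimension $n$ over an algebraically closed field $\Bbbk$. Write $K_X=\Div\omega_0$, and put
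$$R_m=H^0(X,-mK_X)z^m\subset K=\Bbbk(X)(z),\qquad V_m=\bigoplus_{j\leq m}R_j,\qquad\omega=\omega_0\wedge dz.$$
Then $R=\bigoplus R_m$ is the ring of functions on a $\mathbb G_m$-torsor over the smooth locus of $X$, on which $\omega$ has no zero or pole. So $T$ preserves $R$, and $dx/\omega\in R$ for $x\subset R$. As $\omega$ has degree one,
\begin{equation}\label{eq degree}
T^e(R_m)\subset R_{m'}\ \text{ if }m+1=q(m'+1),\qquad T^e(R_m)=0\ \text{ if }q\nmid m+1.
\end{equation}
Since $-K_X$ is big, we obtain a system with $r=n+1$ and $c=1$.

For a valuation $w$ of $K/\Bbbk$, let $w_X$ be its restriction to $\Bbbk(X)$, and set
$$b(w)=\inf\{w(fz^m)/m\mid m>0,\ f\in H^0(X,-m(K_X+B))\}.$$
Suppose that $w_X$ is a non-negative multiple of a divisorial valuation. Since $-(K_X+B)$ is nef and big, its asymptotic order of vanishing along $w_X$ is zero. Hence $b(w)=w_X(K_X+B)+w(z)$. Adjoining $z$ to an orthogonal $p$-basis for $w_X$, we get
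\begin{equation}\label{eq lc}
A(w)-b(w)\geq A_{X,B}(w_X).
\end{equation}
Equality holds for a \emph{Gauss extension}, that is, when $w(\sum f_mz^m)=\min w(f_mz^m)$.

If $w$ is divisorial over any subfield of $K$, then it is trivial on $\Bbbk$ and its residue field has $p$-rank $n$. So it is divisorial over $\Bbbk$, and $w_X$ is divisorial or trivial.

\section{Fibrations with bounded fibers}\label{sec fib}

\subsection{Construction of the base}
We write $\partial^{(\alpha)}$ for the Hasse derivatives attached to a $p$-basis.

\begin{thm}\label{thm gap}
Let $K$ be a field with a finite $p$-basis $x$. Let $V$ be an additive subgroup that generates $K$ and contains the components of its elements. Then there are a subfield $\kappa$, a power $q_0$ of $p$, finitely many $b_j\in V$, and maps $a_j:V\to\kappa$ with the following properties.
\begin{enumerate}
\item For $f\in V$ we have $f^{q_0}=\sum_ja_j(f)b_j^{q_0}$. Moreover $a_j(f)=\sum_\alpha\beta_{j\alpha}(\partial^{(\alpha)}f)^{q_0}$ for finitely many fixed $\beta_{j\alpha}\in K$.
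\item $K/\kappa$ is finitely generated, and $\dim_\kappa\kappa V<\infty$.
\item If $U\subset\kappa$ contains $1$, a $p$-basis of $\kappa$, and all the $a_j(V)$, then there are integers $k(q)=o(q)$ such that $U^{\langle k(q)\rangle}$ spans $\kappa$ over $\kappa^q$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\Omega$ be an algebraic closure of $K$ and $O=\Omega[[y_1,\dots,y_r]]$. Let $\tau:K\to O$ be the Taylor homomorphism $f\mapsto\sum\partial^{(\alpha)}f\,y^\alpha$. Put $E=\Omega\,\tau(V)$. Let $E_M$ consist of the elements of $E$ of order at least $M$, and put $\fb_M=E_MO$.

Since $\tau(f)=\sum\tau(f_\alpha)^q(x+y)^\alpha$, each $g\in E$ can be written as $\sum_{\alpha\in[0,q)^r}g_\alpha^qy^\alpha$ with $g_\alpha\in E$. Hence
\begin{equation}\label{eq gap}
E_{q(M+r)}\subset\fb_M^{[q]},
\end{equation}
where the bracket denotes the Frobenius power. The height of $\fb_M$ is constant for $M\geq M_0$, for some $M_0\geq1$. Choose a prime $\fp\supset\fb_{M_0}$ of this height. It is minimal over every $\fb_M$ with $M\geq M_0$. Define
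$$\kappa=\{f\in K\mid\tau(f)\equiv f\bmod\fp\}.$$

Choose $b_j\in V$ such that the $\tau(b_j)$ form a basis of the finite-dimensional space $E/(E\cap\fp)$. For $f\in V$ write
\begin{equation}\label{eq coeff}
\tau(f)\equiv\sum_j c_j(f)\tau(b_j)\bmod\fp,\qquad c_j(f)\in\Omega.
\end{equation}
Let $\Omega'$ be an algebraic closure of the fraction field of $O/\fp$. Let $\iota:\Omega\to\Omega'$ be any extension of the embedding $f\mapsto\tau(f)\bmod\fp$ of $K$.

\begin{claim}
We have $\iota(c_j(f))=c_j(f)$.
\end{claim}
\begin{proof}
Put $O'=\Omega'[[y]]$, and let $\iota:O\to O'$ act on coefficients. Define an $\Omega$-algebra homomorphism $\sigma:O\to O'$ by
$$\sigma(g)=\sum_\alpha(\partial_y^{(\alpha)}g\bmod\fp)\,y^\alpha.$$
Then $\sigma\tau=\iota\tau$, and the preimage of the maximal ideal under $\sigma$ is $\fp$.

The ring $(O/\fp)\otimes_{\Omega,\iota}\Omega'$ is a domain. It embeds in $O'/\iota(\fp)O'$, because linear independence is detected by finite jets. So there is a prime $\fp'\supset\iota(\fp)$ of $O'$ modulo which the $\iota\tau(b_j)$ are linearly independent over $\Omega'$.

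Let $g\in E_{q(M_0+r)}$ with $q\geq M_0$. Then $\sigma(g)\in\Omega'\iota(E)$, and $\sigma(g)$ has order at least $q$ by \eqref{eq gap}. Therefore $\sigma(g)\in\Omega'\iota(E_{M_0})\subset\fp'$. Thus the prime $\sigma^{-1}(\fp')$ lies between $\fb_{q(M_0+r)}$ and $\fp$, and equals $\fp$. We can now apply both $\sigma$ and $\iota$ to \eqref{eq coeff} and compare the results modulo $\fp'$.
\end{proof}

As $\iota$ was an arbitrary extension, $c_j(f)$ is purely inseparable over $K$. It is also a fixed $\Omega$-linear combination of the $\partial^{(\alpha)}f$ with $|\alpha|<M_0$, so all the $c_j(f)$ lie in one finite extension of $K$. Hence there is $q_0$ such that $a_j(f)=c_j(f)^{q_0}$ always lies in $K$. By the claim it lies in $\kappa$. A $K$-linear projection $\Omega\to K$ gives the second formula of (1), and setting $y=0$ in \eqref{eq coeff} gives the first.

By (1), $K^{q_0}$ lies in the field generated by the $a_j(V)$ and the $b_j$. So $K$ is finitely generated over the field generated by the $a_j(V)$, and hence over $\kappa$. By (1) again, the elements of $V$ have bounded poles on a normal projective model of $K/\kappa$. This proves (2).

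For (3), let $(O_\kappa,\fm)$ be the completion of $\Omega\otimes_{\bF_p}\kappa$ at the kernel of the multiplication map to $\Omega$. It is the power series ring over $\Omega$ in the $\tau(t)-t$, where $t$ runs over a $p$-basis of $\kappa$. The ring $O$ is the completion of the Noetherian ring $O_\kappa\otimes_\kappa K$ at a prime over $\fm$. So $O_\kappa\to O$ is faithfully flat. Since $\fm O\subset\fp$, we get $\dim O_\kappa\leq\operatorname{ht}\fp$.

Take $M>M_0$ and $g\in E_M$. By (1), $g^{q_0}=\sum g_j\tau(b_j)^{q_0}$, where
$$g_j=\sum_\alpha\tau(\beta_{j\alpha})(\partial_y^{(\alpha)}g)^{q_0}\in\Omega\,\tau(U)\subset O_\kappa.$$
These elements have order at least $M-M_0$ in $O$. Let $\fu\subset\fm$ be the ideal generated by all of them. Then $\operatorname{ht}\fu=\operatorname{ht}\fu O\geq\operatorname{ht}\fb_M=\operatorname{ht}\fp$, so $\fu$ is $\fm$-primary. Given $l$, Chevalley's lemma for the injection $O_\kappa\to O$ shows that $\fu\subset\fm^l$ when $M$ is large.

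Choose $k_0$ such that $\tau(U^{\langle k_0\rangle})$ spans $O_\kappa/\fu$. Then $\tau(U^{\langle k+k_0\rangle})$ spans $O_\kappa/\fu^k$. If $kl\geq rq$, this ring surjects onto $O_\kappa/\fm^{[q]}=\Omega\otimes_{\kappa^q}\kappa$. Since $l$ is arbitrary, (3) follows.
\end{proof}

Now consider systems $(K_i,\omega_i,c_i,V^i_m)$ of a fixed $p$-rank $r$. Let $N_i\geq c_i$ be integers not less than their levels. In the ultraproduct $K^*$ of the $K_i$, let $V^*_m$ be the ultraproduct of the $V^i_{mN_i}$. We call the following data the \emph{limit at scale $N_i$}.

\begin{thm}\label{thm limit}
There are subfields $\kappa_i\subset K_i$, with ultraproduct $\kappa$, such that the ring $S=\bigcup_m\kappa V_m^*$ and its fraction field $F$ have the following properties.
\begin{enumerate}
\item The $\omega_i$ define a form on $F$, and $S[1/h]$ is a finitely generated $\kappa$-algebra for some nonzero $h\in S$. On a normal projective model $Y$ of $F/\kappa$ there is an ample effective divisor $H$ with $V_m^*\subset H^0(Y,mH)$ for all integers $m\geq1$.
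\item There are $m_0$, $s\neq0$, and $U\subset\kappa$ with $1\in U$ and $sU\subset V^*_{m_0}$, such that $U^{\langle k(q)\rangle}$ spans $\kappa$ over $\kappa^q$ for some $k(q)=o(q)$.
\item Each divisorial valuation $u$ of $F/\kappa$ \emph{spreads out} to divisorial valuations $u_i$ of $K_i/\kappa_i$. That is, $A(u_i)=A(u)$ for almost all $i$, and for each $f=(f_i)\in F^\times$ we have $u_i(f_i)=u(f)$ for almost all $i$. In particular, for fixed $m$, the $|u_i|$ are uniformly bounded on $V^i_{mN_i}\setminus0$ for almost all $i$.
\item If $N_i$ is the level and $c_i/N_i\to0$, then $F$ is transcendental over $\kappa$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $x$, $h$, and $V$ be the ultraproducts of the data of Lemma \ref{lem fujita}(1) for $N=N_i$. By that lemma, the subfield $K\subset K^*$ generated by $V$ contains every $V_m^*$ and has $p$-basis $x$.

Theorem \ref{thm gap} gives a subfield $\kappa_0\subset K$. By its proof, $\kappa_0$ is finitely generated over the field generated by the $a_j(V)$. Let $U$ be the union of the $a_j(V)$ with a finite set, chosen so that $U$ generates $\kappa_0$ and is as in Theorem \ref{thm gap}(3). The formula for $a_j$ shows that $U$ is an ultraproduct of subsets $U_i\subset K_i$. Since $\partial^{(\alpha)}f=\sum_\beta f_\beta^q\,\partial^{(\alpha)}x^\beta$ for $q>|\alpha|$, it also shows that $sU\subset V^*_{m_0}$ for some $s\neq0$ and $m_0$.

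Let $\kappa_i$ be generated by $U_i$, so that $\kappa\supset\kappa_0$. If $t$ is a $p$-basis of $\kappa_0$, then $U\subset\kappa^p(t)$. Hence $\kappa_i=\kappa_i^p(t_i)$ for almost all $i$, and $\kappa=\kappa^q\kappa_0$. This gives (2).

A basis of $\kappa_0V$ generates $F/\kappa$, and its $i$-th terms generate $K_i/\kappa_i$ for almost all $i$. Comparing $p$-ranks gives
$$\trdeg K_i/\kappa_i\geq\trdeg K/\kappa_0\geq\trdeg F/\kappa.$$
Algebraic relations pass from $F$ to almost all $K_i$, so these numbers are equal. In particular $x$ is a $p$-basis of $F$, and $dx/h$ is the required form. The rest of (1) holds because $\kappa V$ is finite-dimensional and the components of order $q$ of $V_q^*$ lie in $V$.

For (3), take a regular affine model of $F/\kappa$ with a $p$-basis whose first member generates the ideal of the divisor of $u$. Primality and dimension of an ideal are first-order conditions on the coefficients of generators of bounded degree \cite{vdDS}. So for almost all $i$ the same equations define an integral scheme over $\kappa_i$ with a prime divisor and such a $p$-basis. Its function field is $K_i$, since $K_i/\kappa_i$ and $F/\kappa$ have corresponding generators and the same transcendence degree. This proves (3). The last assertion holds because $u$ takes finitely many values on $\kappa V_m^*\setminus0$.

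For (4), suppose that $F/\kappa$ is finite. Then $K^*=F=\kappa V_m^*$ for some $m$. By (2) there is $q\geq8$ such that, for almost all $i$, the group $V^i_{qN_i/8}$ contains a basis $(f_j)$ of $K_i$ over $K_i^q$. Let $L_i$ be the field generated by $V^i_{\lfloor N_i/2\rfloor}$.

For $g\in V^i_{N_i}$ write $gf_j=\sum_k c_{jk}^qf_k$. Then $T^e(gf_jf_l)=\sum_kc_{jk}T^e(f_kf_l)$. Both matrices of values of $T^e$ have entries in $L_i$, and the second is invertible. So $c_{jk}\in L_i$. The $q$-th power of the matrix $(c_{jk}^q)$ is the scalar $g^q$. Hence $g^q\in L_i^q$ and $g\in L_i$. Thus $L_i=K_i$, contrary to the definition of the level.
\end{proof}

\subsection{Horizontal valuations}\label{sec horizontal}
Keep $\kappa$ and $U$ as in Theorem \ref{thm limit}. Let $L/\kappa$ be a finitely generated extension with a form. Let $G\subset L$ be a subring with a decreasing, exhaustive, multiplicative filtration by subgroups $G^a$, $a\in\bR$. Suppose that
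\begin{equation}\label{eq closed}
T^e(G^a)\subset G^{a/q},\qquad sU\subset G^{a_0}\ \text{ for some }s\neq0\text{ and }a_0.
\end{equation}
On $S=\kappa G$ define
$$\lambda(f)=\lim_{l\to\infty}\frac1l\sup\{a\mid f^l\in\kappa G^a\},$$
and assume that it is finite for $f\neq0$. It satisfies
\begin{equation}\label{eq seminorm}
\lambda(f+g)\geq\min\{\lambda(f),\lambda(g)\},\quad\lambda(fg)\geq\lambda(f)+\lambda(g),\quad\lambda(f^l)=l\lambda(f).
\end{equation}

\begin{lem}\label{lem key}
Let $J=J_x$ for a $p$-basis $x$ of $L$. If $0\neq t\in sS$ and $t/J\in S$, then $\lambda(t/J)\geq\lambda(t)$.

Suppose in addition that $S$ is graded, that the $G^a$ and $s$ are homogeneous, and that $t$ and $t/J$ have degree $m$. If $T^e(G^a_{qm})\subset G_m^{a/q+\gamma}$ for all $a$ and all $e\geq1$, then $\lambda(t/J)\geq\lambda(t)+\gamma$.
\end{lem}
\begin{proof}
Let $a<\lambda(t)$ and $k=k(q)$. For large $q$, the element $g=(t/s)^k(t/J)t^{q-k-1}$ lies in $\kappa G^{qa}$. Since $s^k\kappa$ is spanned over $\kappa^q$ by $(sU)^{\langle k\rangle}$, we get from \eqref{eq T} that
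$$t/J=T^e(t^q/J)=T^e(s^kg)\in\kappa\,T^e(G^{qa+ka_0}).$$
In the graded case only the part of degree $qm$ is needed on the right. Let $q\to\infty$.
\end{proof}

\begin{lem}\label{lem zorn}
Suppose that $S$ has fraction field $L$ and that some $S[1/h]$ is finitely generated over $\kappa$. Then there is $0\neq t_0\in S$ with the following property. For every nonzero $t\in t_0S$ there is a valuation $v$ of $L/\kappa$ with $v\geq\lambda$ on $S$, $v(t)=\lambda(t)$, and $A(v)\leq0$.
\end{lem}
\begin{proof}
Choose $t_0\in sS$ such that $S[1/t_0]$ is finitely generated and regular, and the form has no zero or pole on it. Let $\mathcal N$ be the set of functions $\mu:S\to\bR\cup\{\infty\}$ such that
\begin{itemize}
\item $\mu\geq\lambda$, $\mu(1)=0$, and $\mu$ satisfies \eqref{eq seminorm};
\item $\mu(tf)=\lambda(t)+\mu(f)$ for all $f$;
\item $\mu(f/J_x)\geq\mu(f)$ whenever $f\in sS$ and $f/J_x\in S$.
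\end{itemize}
For $\mu(g)<\infty$, let $\mu_g(f)$ be the increasing limit of $\mu(g^lf)-l\mu(g)$. Then $\lambda_t\in\mathcal N$ by Lemma \ref{lem key}. The set $\mathcal N$ is stable under $\mu\mapsto\mu_g$ and under suprema of chains. A maximal element $v$ therefore exists and equals every $v_g$. So $v(fg)=v(f)+v(g)$ for all $f$ and $g$.

The prime ideal $\fp=v^{-1}(\infty)$ does not contain $t_0$. Suppose that $\fp\neq0$, and take a $p$-basis $x$ of the regular local ring $S_\fp$ with $x_1\in\fp$. Then $J_x\in\fp S_\fp$. Choose $g\in S\setminus\fp$ with $gJ_x\in sS$. We obtain $v(g)\geq v(gJ_x)=\infty$, a contradiction.

Thus $v$ extends to a valuation of $L$. It is non-negative, hence trivial, on $\kappa$. The last condition defining $\mathcal N$ gives $v(J_x)\leq0$ for all $x$.
\end{proof}

\begin{prop}\label{prop pole}
In Theorem \ref{thm limit}, suppose that $c_i/N_i\to0$. Then there are finitely many divisorial valuations of $F/\kappa$ with $A\leq0$ such that every $f\in S$ transcendental over $\kappa$ has a pole along one of them.
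\end{prop}
\begin{proof}
Let $G^a$ consist of the $(f_i)$ with $f_i\in V^i_{m_i}$ and $\lim m_i/N_i\leq-a$, and put $G^a=0$ for $a>0$. Then \eqref{eq closed} holds. If $f$ is transcendental, it has a pole on $Y$, so $\lambda(t_0f^l)\to-\infty$ as $l\to\infty$ by Theorem \ref{thm limit}(1). Apply Lemma \ref{lem zorn} to $t=t_0f^l$ with $l$ large. Since $v(t_0)\geq\lambda(t_0)$, we get $v(f)<0$, and $A(v)\leq0$.

Fix a log smooth model on whose interior all of $S$ is regular. By \eqref{eq retract}, we may take $v$ in its skeleton. The part of the skeleton where $A\leq0$ is a finite union of rational polyhedral cones. By concavity, $f$ has a pole along the primitive generator of one of their rays.
\end{proof}

\section{Boundedness of birationality}

\begin{thm}\label{thm bir}
The level of the anti-canonical system of an $n$-dimensional $\epsilon$-lc weak log Fano pair is at most a number $N_0=N_0(n,\epsilon,p)$.
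\end{thm}
\begin{proof}
Suppose that pairs $(X_i,B_i)$ have levels $N_i\to\infty$, and take the limit at scale $N_i$. By Theorem \ref{thm limit}(4) and Proposition \ref{prop pole}, there is a divisorial valuation $u$ with $A(u)\leq0$ that is negative on some element of $V_1^*$. Spread it out to $u_i$.

Lemma \ref{lem fujita}(2), with $v=0$ and $k=N_i$, gives
$$-b(u_i)\leq\Delta(0,u_i)=O(1/N_i).$$
By \eqref{eq lc} and the $\epsilon$-lc condition, $u_i$ is trivial on the function field of $X_i$ for almost all $i$. Then $b(u_i)=u_i(z)$, and \eqref{eq lc} gives $-O(1/N_i)\leq u_i(z)\leq A(u_i)\leq0$. So the integer $u_i(z)$ is zero, and $u_i\geq0$ on the whole anti-canonical ring. This contradicts the choice of $u$.
\end{proof}

\section{Approximation of valuations}\label{sec approx}

In this section $\kappa$ is any $F$-finite field, and $F/\kappa$ is finitely generated of transcendence degree $d\geq1$, with $p$-rank $r$ and a form $\omega$. Let $Y$ be a normal projective model. Let $H$ be an ample effective Cartier divisor such that $Y\setminus H$ is regular and $\omega$ has no zero or pole there.

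Put $V_m=H^0(Y,\lfloor m\rfloor H)$. Applying \eqref{eq C} and the definition of $A$ to the components of $H$, we find $c$ for which this is a system, with $dx/\omega\in V_{rm+c}$ for every $p$-basis $x\subset V_m$. Write
$$\|v-w\|=\max\{\Delta(v,w),\Delta(w,v)\},\qquad\|v-w\|_M=\frac1M\sup_{V_M}|v-w|.$$

\begin{thm}\label{thm approx}
Let $v$ be a valuation of $F/\kappa$ with $A(v)<\infty$. Suppose that for some $C_0>0$, all valuations $w$ of $F/\kappa$ satisfy
\begin{equation}\label{eq slope}
A(w)\geq A(v)-C_0\|v-w\|.
\end{equation}
Then for every $\eta>0$ there are an integer $Q\geq1$ and a divisorial or trivial valuation $w$ such that
$$\|Qv-w\|+|A(w)-QA(v)|<\eta.$$
\end{thm}

The proof occupies the rest of the section. Constants may depend on the above data, but not on the large integer $N$. We put $M=(r+3)N$ and
$$\delta_N=\inf\{\delta_x(v)\mid x\subset V_N\text{ is a $p$-basis}\}.$$

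\subsection{Minimizers}
Apply Lemma \ref{lem fujita}(2) with $k=N$ to $(v,w)$ and to $(w,v)$. Since $\delta_x(w)\leq\delta_x(v)+A(w)-A(v)+(r+1)M\|v-w\|_M$, we obtain
$$\|v-w\|\leq C_1\|v-w\|_M+\frac{\delta_N+\max\{0,A(w)-A(v)\}}N,$$
where $C_1$ depends only on $r$. Both this inequality and \eqref{eq slope} remain true for $Qv$, with $Q\delta_N$ in place of $\delta_N$.

Put $C_2=C_0C_1+1$. For a norm $\lambda$ on $V_M$ define
$$\Psi(w)=A(w)+C_2\|\lambda-w\|_M.$$
If $\Psi(w)\leq\Psi(Qv)$, then $A(w)-QA(v)\leq2C_2\|\lambda-Qv\|_M-C_2\|Qv-w\|_M$. Combining this with the two preceding inequalities gives
\begin{equation}\label{eq close}
\|Qv-w\|+|A(w)-QA(v)|=O\big(\|\lambda-Qv\|_M+Q\delta_N/N\big).
\end{equation}

Take a log smooth model whose boundary contains the preimage of $H$ and the divisors of a basis adapted to $\lambda$. Retraction does not increase $\Psi$. Indeed, it does not increase $A$ or $\sup(w-\lambda)$, and $\sup(\lambda-w)$ is attained on the adapted basis. On the skeleton, $\Psi$ is lower semicontinuous, and $\{\Psi\leq\Psi(v)\}$ is bounded by \eqref{eq close}. So $\Psi$ attains its minimum, and the minimizers in the skeleton form a compact set.

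Well-order $\bigcup V_m\setminus0$ so that each $V_m\setminus0$ is an initial segment. Minimizing $w(g)$ successively for all $g$ on this compact set, we get a monomial valuation $w_\lambda$. By retraction again,
\begin{equation}\label{eq lex}
w_\lambda\text{ is lexicographically least among all minimizers of }\Psi.
\end{equation}

Fix $w=w_\lambda$. Let $\wt F$ be the fraction field of its graded ring. It is finitely generated of transcendence degree $d$ over $\kappa$. Denote the initial form of $f$ by $\wt f$, and the span of the initial forms of $V_m$ by $\wt V_m$. Then $\dim\wt V_m=\dim V_m$.

A $p$-basis $x$ is orthogonal for $w$ exactly when $\wt x$ is a $p$-basis of $\wt F$. For such an $x$, give $\wt F$ the form $\wt\omega=\wt J_x\dlog\wt x$. By orthogonality, its operator $\wt T$ satisfies
\begin{equation}\label{eq symbol}
\wt T^e(\wt f)=\begin{cases}\wt{T^ef}&\text{if equality holds in \eqref{eq C} for $w$ and $f$,}\\0&\text{otherwise.}\end{cases}
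\end{equation}
So $\wt T$ is independent of $x$, and hence so is $\wt\omega$ up to $\bF_p^\times$. It follows that the $\wt V_m$ form a system with the same constant $c$.

\begin{lem}\label{lem perturb}
Let $u$ be a valuation of $\wt F/\kappa$ with $A(u)<\infty$, and let $m\geq M$. For small $t>0$ there are valuations $w_t$ of $F/\kappa$ with
$$A(w_t)\leq A(w)+tA(u),\qquad w_t(f)\leq w(f)+tu(\wt f)\quad(f\in V_m),$$
and the second inequality is an equality on a basis of $V_M$ adapted to $\lambda$. In particular,
$$\Psi(w_t)\leq\Psi(w)+t\Big(A(u)+\frac{C_2}M\sup_{f\in V_M}|u(\wt f)|\Big).$$
\end{lem}
\begin{proof}
The map $\nu(f)=(w(f),u(\wt f))$ is a valuation with values in $\bR^2$, ordered lexicographically. Enlarge the log smooth model above so that its boundary also contains the divisors of a basis of $V_m$ adapted to $w$. At the center of $\nu$, take $y_j$ and $x$ as in Subsection \ref{sec cartier}. For small $t\geq0$, let $w_t$ be monomial with weights $w(y_j)+tu(\wt y_j)$. Then $w_t(f)=w(f)+tu(\wt f)$ on both bases and for $f=J_x$. In particular, $w_0\geq w$ on $V_m$.

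For $f\in V_m$, some monomial $y^\alpha$ in the expansion of $f$ has $\nu(y^\alpha)\leq\nu(f)$. Since $w(y^\alpha)\geq w_0(f)\geq w(f)$, we get $w(y^\alpha)=w(f)$ and $u(\wt y^\alpha)\leq u(\wt f)$. This bounds $w_t(f)$ as required.

Finally, $A(w_t)=w(J_x)+tu(\wt J_x)$. If $w(J_x)<A(w)$, the bound holds for small $t$. Otherwise $\wt T$ fixes $1/\wt J_x$ by \eqref{eq symbol}, and \eqref{eq C} for $u$ gives $u(\wt J_x)\leq A(u)$.
\end{proof}

\begin{lem}\label{lem level}
There is an integer $C_3\geq r+3$, independent of $N$ and $\lambda$, such that the system $\wt V_m$ has level at most $C_3N$.
\end{lem}
\begin{proof}
Suppose that we have $N_i$ and $\lambda_i$ whose levels $N_i'$ satisfy $N_i'/N_i\to\infty$. Let $F'/\kappa'$ be the limit at scale $N_i'$. Take the valuations $u^1,\dots,u^l$ of Proposition \ref{prop pole} and spread them out. A sequence of nonzero elements of $\wt V^i_{M_i}$ has all its powers in $\wt V_1^*$, so it is algebraic over $\kappa'$. Hence, for almost all $i$, every $u^j_i$ vanishes on $\wt V^i_{M_i}\setminus0$.

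Let $g_i$ be the first element in the well-ordering such that $u_i^j(\wt g_i)\neq0$ for some $j$. Since $F'/\kappa'$ is transcendental, $g_i$ exists and lies in $V_{N_i'}$. The element $(\wt g_i)$ is transcendental over $\kappa'$, so we may choose $j$ with $u_i^j(\wt g_i)<0$ for almost all $i$. Lemma \ref{lem perturb} applied to $u_i^j$ gives a minimizer of $\Psi$ that contradicts \eqref{eq lex}.
\end{proof}

\begin{lem}\label{lem height}
There is a constant $k_0\geq1$ with the following properties, for all large $N$ and all $\lambda$.
\begin{enumerate}
\item There are real numbers $t_1,\dots,t_{d'}$, with $d'\leq d$, such that each value of $w_\lambda$ on $V_M$ is an integer combination of them with coefficients of size at most $N^{k_0}$.
\item If $\lambda$ is $\bZ$-valued, then $Q'w_\lambda$ is $\bZ$-valued for a positive integer $Q'\leq N^{k_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
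Put $M'=rC_3N+c$, and let $\Sigma$ be the set of initial forms of $V_{M'}\setminus0$. It generates $\wt F$, and it contains a $p$-basis $\wt x$ together with $d\wt x/\wt\omega$. Choose a transcendence basis $z=(z_1,\dots,z_d)$ in $\Sigma$, and let $\xi\in\bR^d$ be its vector of $w$-degrees.

Since $\dim\wt V_m=O(m^d)$, counting monomials gives $D=O(N^d)$ with two properties. First, $[\wt F:\kappa(z)]\leq D$. Second, each $g\in\Sigma$ satisfies an irreducible relation $P_g(z,g)=0$ over $\kappa$ of degree at most $D$. This relation is homogeneous for the $w$-degree. It contains monomials $z^\alpha$ and $z^\beta g^j$ with $j>0$. Put $\ell_g(\theta)=\langle\alpha-\beta,\theta\rangle/j$, so that $g$ has $w$-degree $\ell_g(\xi)$.

Let $\Lambda\subset\bR^d$ be the orthogonal complement of all integer vectors that are orthogonal to $\xi$ and have entries of size at most $2D^2$. For $\theta\in\Lambda$, every $P_g$ is homogeneous for the weights $(\theta,\ell_g(\theta))$.

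For rational $\theta\in\Lambda$, we claim that the weights $\ell_g(\theta)$ define a grading of $\kappa[\Sigma]$. Let $\zeta$ be a variable, and extend $z_j\mapsto\zeta^{\theta_j}z_j$ to an embedding of $\wt F$ in an algebraic closure of $\kappa(z,\zeta)$. It sends $g$ to $\zeta^{\ell_g(\theta)}$ times a root of $P_g(z,\cdot)$. These roots are algebraic over $\kappa(z)$. So the homogeneous parts of any relation among elements of $\Sigma$ are again relations, which proves the claim.

Let $u_\theta$ be the lowest-degree valuation of this grading. The homogeneous $p$-basis $\wt x$ is orthogonal for it. So $A(u_\theta)=u_\theta(\wt J_x)$ is linear in $\theta$.

The space $\Lambda$ has a basis of integer vectors $\theta^1,\dots,\theta^{d'}$ of size $N^{O(1)}$. The ramification index of $u_{\theta^j}$ over $\kappa(z)$ is at most $D$. After multiplying $\theta^j$ by it, all the $\ell_g(\theta^j)$ are integers of size $N^{O(1)}$. Writing $\xi=\sum t_j\theta^j$ proves (1).

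For (2), put $\sigma_0=\sup_{V_M}|w-\lambda|$. For each $f\in V_M$ and each sign with $w(f)=\lambda(f)\pm\sigma_0$, consider the equation
$$\ell_{\wt f}(\theta)=\lambda(f)\pm\sigma,\qquad(\theta,\sigma)\in\Lambda\times\bR.$$
We claim that $(\xi,\sigma_0)$ is the only solution of this system. Otherwise the homogeneous system has a rational solution $(\theta,\sigma)$ with $\theta\neq0$. Only finitely many triples $(w(f),\lambda(f),\ell_{\wt f}(\theta))$ occur. So Lemma \ref{lem perturb} for $u_{\pm\theta}$, with $m=M'$, gives valuations $w_t^\pm$ with
$$\Psi(w_t^\pm)\leq\Psi(w)\pm t\big(A(u_\theta)+C_2\sigma/M\big)$$
for small $t>0$. Both are therefore minimizers. The first $f$ with $u_\theta(\wt f)\neq0$ lies in $V_{M'}$, and $u_{-\theta}=-u_\theta$ on $\Sigma$. So one of the $w_t^\pm$ contradicts \eqref{eq lex}, and the claim follows.

In the basis $\theta^j$, the system has integer coefficients of size $N^{O(1)}$ and integer constant terms. By Cramer's rule the $t_j$ have a common denominator of size $N^{O(1)}$. This proves (2), because the $w$-degrees of $\Sigma$ generate the value group of $w$.
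\end{proof}

\subsection{Decay of the defect}

\begin{prop}\label{prop decay}
For every $l>0$ there are arbitrarily large $N$ with $\delta_N\leq N^{-l}$.
\end{prop}
\begin{proof}
Suppose not. Then $N^{l+1}\delta_N\to\infty$. For large $i$, let $N_i$ minimize this quantity among $N\geq i$, and write $\delta^i=\delta_{N_i}>0$. Thus
\begin{equation}\label{eq plateau}
\delta_{kN_i}\geq k^{-l-1}\delta^i\quad\text{for all integers }k\geq1.
\end{equation}

\begin{claim}\label{claim gain}
For each $k$ there is $\gamma>0$ such that, for almost all $i$ and all $g\in V_{kN_i}$,
$$v(Tg)+A(v)\geq\frac1p\big(v(g)+A(v)\big)+\gamma\delta^i.$$
\end{claim}
\begin{proof}
Otherwise there are $g_i\in V_{kN_i}$ for which the two sides of \eqref{eq C}, with $e=1$, differ by $o(\delta^i)$. In the ultrapower of $F$, let $L$ be the field generated by the sequences of degree $O(N_i)$. By Lemma \ref{lem fujita}(1), a fixed $p$-basis of $F$ in $\bigcup V_m$ is also one of $L$.

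The valuation $v$ induces a valuation $\bar v$ on $L$, with values in the ultrapower of $\bR$ modulo the convex subgroup of sequences that are $o(\delta^i)$. Put $g=(g_i)$, $g'=Tg$, and $\phi(f)=T(gf)/g'$. Then
$$\phi(1)=1,\qquad\bar v(\phi f)\geq\bar v(f)/p.$$

Choose a maximal family $x_1,\dots,x_{r'}$ of sequences of degree $O(N_i)$ whose initial forms for $\bar v$ are $p$-independent. Then $r'\leq r$. The initial forms of the $x^\alpha$, $\alpha\in[0,q)^{r'}$, span the graded ring of $(L,\bar v)$ over its $q$-th powers. So for $f\in L^\times$ we can write
$$1=f\sum_\alpha b_\alpha^qx^\alpha+f',\qquad\bar v(f')>0.$$
Applying $\phi^e$ shows that $\phi^e(fx^\alpha)\neq0$ for some $\alpha$.

We have $\phi(f/g'^2)=T(gfg'^{p-2})/g'^2$. Iterating, we find a constant $C$, independent of $q$, such that $f\mapsto(g_i'^2\phi_i^e(fx_i^\alpha))_\alpha$ sends $V_{qN_i}$ to a sum of $q^{r'}$ copies of $V_{CN_i}$. Here the index $i$ denotes $i$-th terms. This map is injective for almost all $i$, and it takes multiplication by $a^q$ to multiplication by $a$ for $a\in\kappa$. Since $[\kappa:\kappa^q]=q^{r-d}$, we get
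$$q^{r-d}\dim V_{qN_i}\leq q^{r'}\dim V_{CN_i}.$$
Letting $i\to\infty$ gives $q^r\leq C^dq^{r'}$ for every $q$. So $r'=r$.

Thus $x$ is an orthogonal $p$-basis for $\bar v$, and $p\,\bar v(g'J_x)\geq\bar v(gJ_x)$. By the choice of $g$, this means that $\delta_{x_i}(v)=o(\delta^i)$, which contradicts \eqref{eq plateau}.
\end{proof}

Let $w_i$ be the minimizer for $\lambda=v|_{V_{M_i}}$. By \eqref{eq close},
\begin{equation}\label{eq near}
\|v-w_i\|+|A(v)-A(w_i)|=O(\delta^i/N_i).
\end{equation}
By Lemma \ref{lem level}, we can form the limit $F'/\kappa'$ of the graded systems of the $w_i$ at scale $C_3N_i$.

If $u$ is a divisorial valuation of $F'/\kappa'$, then the $u_i$ are uniformly bounded on $\wt V^i_{M_i}\setminus0$, and in particular trivial on $\kappa$. Lemma \ref{lem perturb} gives $A(u)\geq-O(1/N_i)$. Hence $A(u)\geq0$. So the limit form has at most simple poles on a log smooth model of $F'/\kappa'$.

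Cover this model by finitely many charts with $p$-bases as in Subsection \ref{sec cartier}. The corresponding functions $J_1,\dots,J_k$ are regular on their charts. Every Krull valuation of $F'/\kappa'$ has a center in some chart, so none is positive on all the $1/J_j$. Therefore these elements generate the unit ideal of $\kappa'[1/J_1,\dots,1/J_k]$. That is,
\begin{equation}\label{eq identity}
1=P(1/J_1,\dots,1/J_k)
\end{equation}
for a polynomial $P$ over $\kappa'$ without constant term.

We now filter the limit by $v-w_i$. For an integer $m\geq0$ and $a\in\bR$, let $G_m^a\subset F'$ consist of the sequences $(f_i)$ such that $f_i$ lies in the span of
$$\{\wt g\mid g\in V_{m_i},\ v(g)-w_i(g)\geq a_i\delta^i\}$$
for some $m_i$ and $a_i$ with $m_i/(C_3N_i)\to m$ and $a_i\to a$. These groups are multiplicative in $(m,a)$. By \eqref{eq near} there is $C$ such that $G_m^a=0$ for $a>Cm$ and $\wt V_m^*\subset G_m^{-Cm}$.

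Let $g$ have degree $(qm+o(1))C_3N_i$, where $e\geq1$, and suppose that $\wt T^e(\wt g)\neq0$. By \eqref{eq symbol}, equality holds in \eqref{eq C} for $w_i$. For $v$ we apply \eqref{eq C} to the first $e-1$ steps, and Claim \ref{claim gain} to $T^{e-1}g\in V_{(pm+1)C_3N_i}$. Since $A(v)-A(w_i)=o(\delta^i)$, we conclude that
$$\wt T^e(G^a_{qm})\subset G_m^{a/q+\gamma_m},$$
where $\gamma_m>0$ depends only on $m$.

Thus Subsection \ref{sec horizontal} applies to $G^a=\bigoplus_mG_m^a\zeta^m\subset F'(\zeta)$, with the form $\wt\omega\wedge\dlog\zeta$ and with $s\zeta^{m_0}$ in place of $s$. Denote the resulting function on $\kappa'G$ by $\lambda'$. Choose a nonzero homogeneous multiple $t$ of $s\zeta^{m_0}$ in $\kappa'G$ such that all $t/J_j$ lie in $\kappa'G$. If $t$ has degree $m$, Lemma \ref{lem key} gives $\lambda'(t/J_j)\geq\lambda'(t)+\gamma_m$ for all $j$. Multiplying \eqref{eq identity} by $t^{\deg P}$ and using \eqref{eq seminorm}, we get
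$$\deg P\cdot\lambda'(t)\geq\deg P\cdot\lambda'(t)+\gamma_m,$$
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm approx}]
By Proposition \ref{prop decay}, take $N$ large with $\delta_N\leq N^{-(3d+2)k_0}$. Apply Lemma \ref{lem height}(1) to the norm $v|_{V_M}$. By \eqref{eq close}, its minimizer differs from $v$ by $O(\delta_N)$ on $V_M$.

By Dirichlet's theorem there is a positive integer $Q=O(N^{3dk_0})$ such that each $Qt_j$ is within $N^{-3k_0}$ of an integer. Then every value of $Qv$ on $V_M$ is within $O(N^{-2k_0})$ of an integer. Let $\lambda(f)$ be the integer nearest to $Qv(f)$. Rounding is monotone, so $\lambda$ is a norm. By \eqref{eq close},
$$\|Qv-w_\lambda\|+|A(w_\lambda)-QA(v)|=O(N^{-2k_0}).$$
Take $Q'$ from Lemma \ref{lem height}(2). The valuation $Q'w_\lambda$ is monomial and $\bZ$-valued, hence divisorial or trivial. It approximates $QQ'v$ with error $O(N^{-k_0})$.
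\end{proof}

\section{Boundedness of volumes and of log canonical thresholds}

Consider a sequence of $n$-dimensional $\epsilon$-lc weak log Fano pairs $(X_i,B_i)$ over fields $\Bbbk_i$, with their anti-canonical systems. By Theorem \ref{thm bir}, we can take the limit $F/\kappa$ at the constant scale $N_0$. In this section $V_m$ and $R_m$ denote the ultraproducts of the $V_m^i$ and $R_m^i$, without rescaling. We choose the $p$-basis $x\subset V_{N_0}$ to be homogeneous, and put $h=dx/\omega$. The next lemma uses only parts (1) and (3) of Theorem \ref{thm limit}.

\begin{lem}\label{lem rigid}
Let $v_i$ be valuations of $K_i/\Bbbk_i$ such that $A(v_i)$ is bounded, $b(v_i)=0$, and $|v_i|\leq m$ on $V^i_m\setminus0$. Put $v_\infty=\lim v_i$ on $\bigcup V_m$. Let $v$ be a valuation of $F/\kappa$ and $a\in\bR$ with
$$A(v)+a\leq0,\qquad v_\infty-v\leq am\ \text{ on }V_m\text{ for all integers }m\geq1.$$
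Then there is $\beta\in\bR$ such that $v=\beta m$ on $R_m\setminus0$ for all $m$.
\end{lem}
\begin{proof}
Enlarge $H$ so that Section \ref{sec approx} applies, keeping $V_m\subset H^0(Y,mH)$. Let $C$ bound the numbers $\delta_{x_i}(v_i)$. For a valuation $w$ of $F/\kappa$ put
$$\Delta_k(w)=\frac1k\Big(C+\sup_{V_{k+(r+2)N_0}}(v_\infty-w)+|(v_\infty-w)(h)|+\sum_j|(v_\infty-w)(x_j)|\Big).$$
Then $\limsup_k\Delta_k(w)\leq a+\|v-w\|$.

If $w$ is a multiple of a divisorial valuation, spread it out to $w_i$. We have $-b(w_i)\leq\Delta(v_i,w_i)$. So Lemma \ref{lem fujita}(2) and \eqref{eq lc} give
\begin{equation}\label{eq limitlc}
A(w)+\Delta_k(w)\geq\lim_iA_{X_i,B_i}\big((w_i)_{X_i}\big)\geq0.
\end{equation}

For an arbitrary $w$, retract to a model on whose interior $h$, the $x_j$, and a $w$-adapted basis of $\kappa V_{k+(r+2)N_0}$ are units. This does not increase $A+\Delta_k$. Approximating the weights by rational numbers, we find that $A(w)+\Delta_k(w)\geq0$. Letting $k\to\infty$ yields
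$$A(w)\geq-a-\|v-w\|\geq A(v)-\|v-w\|.$$

Suppose that the conclusion fails. Then $v(f)\neq v(g)$ for some $f,g\in R_m$. Take $Q$ and $w$ from Theorem \ref{thm approx}, with $\eta$ so small that $2\eta<\epsilon$ and $2m\eta<|v(f/g)|$. Then $w(f/g)\neq0$, so $(w_i)_{X_i}$ is divisorial for almost all $i$. Apply \eqref{eq limitlc} with $Qv_i$ in place of $v_i$, and let $k\to\infty$. We get
$$\epsilon\leq A(w)+Qa+\|Qv-w\|\leq Q\big(A(v)+a\big)+\eta\leq\eta,$$
a contradiction.
\end{proof}

\begin{thm}\label{thm mult}
There is $\mu=\mu(n,\epsilon,p)$ such that $\operatorname{mult}_PD\leq\mu$ for every $n$-dimensional variety $X$ of $\epsilon$-Fano type, every smooth point $P\in X$, and every effective $D\sim_\bQ-K_X$.
\end{thm}
\begin{proof}
Suppose that the suprema $\mu_i$ of these multiplicities at points $P_i\in X_i$ tend to infinity. Let $\nu_i$ be the Gauss extension with
$$\nu_i(fz^m)=\operatorname{mult}_{P_i}(\Div f-mK_{X_i})/\mu_i.$$
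Then $0\leq\nu_i\leq m$ on $V^i_m\setminus0$, $\Delta(\nu_i,0)=1$, and $A(\nu_i)=n/\mu_i\to0$. Put $\nu=\lim\nu_i$. By Lemma \ref{lem fujita}(2) with $k$ large, $\nu$ is positive on a nonzero element of some $R_m$.

Give $F(\zeta)$ the form $\omega\wedge d\zeta$, and set
$$G^a=\bigoplus_{m\geq0}\{f\in V_m\mid\nu(f)\geq a\}\,\zeta^m.$$
Here $T^e(f\zeta^m)$ equals $T^e(f)\zeta^{m'}$ if $m+1=q(m'+1)$, and is zero if $q\nmid m+1$. So \eqref{eq degree} and \eqref{eq C} give $T^e(G^a)\subset G^{a/q}$. Moreover $sU\zeta^m\subset G^0$ for some $m$.

Lemma \ref{lem zorn} provides a valuation of $F(\zeta)/\kappa$. Let $v$ be its restriction to $F$, and let $a$ be its value on $\zeta$. Adjoining $\zeta$ to $p$-bases of $F$, we see that $A(v)+a\leq0$. Also
$$v(f)+am\geq\nu(f)\geq0\qquad(f\in V_m).$$
By Lemma \ref{lem rigid} with $v_i=0$, we have $v=\beta m$ on $R_m\setminus0$. Since $\nu$ is somewhere positive, $\beta+a>0$. But $J_x$ is a quotient of homogeneous elements and has degree one. So $A(v)\geq v(J_x)=\beta>-a$, a contradiction.
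\end{proof}

Counting jets at a smooth point, we deduce that
\begin{equation}\label{eq sections}
h^0(X,-mK_X)\leq\binom{\lfloor\mu m\rfloor+n}{n}.
\end{equation}

\begin{thm}\label{thm alpha}
There is $\alpha=\alpha(n,\epsilon,p)>0$ such that $A_{X,B}(\ord_E)\geq\alpha|\ord_EG|$ for every $n$-dimensional $\epsilon$-lc weak log Fano pair $(X,B)$, every prime divisor $E$ over $X$, and every $G\sim_\bQ-(K_X+B)$ with $G+B\geq0$.
\end{thm}
\begin{proof}
Such a $G$ equals $\frac1m\Div f-(K_X+B)$ with $fz^m\in R$. The Gauss extension of $\ord_E$ with $b=0$ takes the value $m\ord_EG$ on $fz^m$. By \eqref{eq lc}, its value of $A$ is $A_{X,B}(\ord_E)$. So if the theorem fails, after rescaling we obtain Gauss extensions $v_i$ with
$$b(v_i)=0,\qquad\max\{\Delta(v_i,0),\Delta(0,v_i)\}=1,\qquad A(v_i)\to0.$$

This time take $\kappa_i=\Bbbk_i$, and define $F$ as before. By \eqref{eq sections}, $\dim_\kappa V_m=O(m^{n+1})$. So $F/\kappa$ and $K_i/\Bbbk_i$ have corresponding finite sets of generators and the same transcendence degree. Parts (1) and (3) of Theorem \ref{thm limit} therefore hold, with the same proof.

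The limit $v=\lim v_i$ is a valuation of $F/\kappa$, and $A(v)\leq\lim A(v_i)=0$. By Lemma \ref{lem rigid} with $a=0$, we have $v=\beta m$ on $R_m\setminus0$. Let $w_i$ be the Gauss extension of the trivial valuation with $w_i(z)=\beta$. Then $v_i-w_i$ tends to zero uniformly on $V^i_m\setminus0$ for each $m$. By Lemma \ref{lem fujita}(2), both $\Delta(v_i,w_i)$ and $\Delta(w_i,v_i)$ tend to zero. Hence $\beta=\lim b(v_i)=0$. So $w_i$ is trivial, which contradicts the normalization of $v_i$.
\end{proof}

\section{Proof of the main theorem and the corollary}

\begin{proof}[Proof of Theorem \ref{thm main}]
Part (ii) follows from \eqref{eq sections}, with $M=\mu^n$. Part (iii) follows from Theorem \ref{thm alpha}, where we may assume that $\alpha\leq1$.

For (i), let $I$ be the set of $1\leq j\leq N_0$ with $R_j\neq0$, and choose $0\neq g_j\in R_j$ for $j\in I$. By Theorem \ref{thm bir}, the field $\Bbbk(X)$ is generated by the spaces $R_j/g_j$ and the Laurent monomials of degree zero in the $g_j$. The lattice of exponents of these monomials depends only on $I$. Choose a basis of it and clear denominators. We find $m_I$, depending only on $I$, such that quotients of elements of $R_{m_I}$ generate $\Bbbk(X)$. The same then holds for all multiples of $m_I$. There are finitely many possible sets $I$, and we let $m$ be a common multiple of the $m_I$.
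\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
By Theorem \ref{thm main}, we have $m^{-n}\leq\Vol(X,-K_X)\leq M$, and $|-mK_X|$ maps $X$ birationally onto a variety of degree at most $m^nM$. After a general projection, $X$ is birational to a hypersurface of degree at most $m^nM$ in $\mathbb P^{n+1}$. These hypersurfaces form a bounded family.
\end{proof}

\end{document}
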